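\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage[british]{babel}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathtools,enumitem}
\usepackage[colorlinks,citecolor=blue,urlcolor=black,linkcolor=blue,linktocpage]{hyperref}

\renewcommand{\phi}{\varphi}
\newcommand{\defeq}{\mathrel{\mathop:}=}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Env}{\mathcal{E}}
\newcommand{\Fin}{\mathcal{F}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\M}{M}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\id}{id}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
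\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\setlist{noitemsep}

\title[Banach representations and continuous geometries]{Banach representations and von Neumann's continuous geometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every Banach space carrying a non-trivial weakly continuous representation of the unit group of a non-discrete irreducible, continuous ring is shown to contain $\ell^{1}$. This extends a theorem of Schneider and Thom on unitary representations. It also yields Polish groups without non-trivial tame flows, answering a question of Glasner and Megrelishvili.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Von Neumann conceived \emph{continuous geometries}~\cite{vN} as an alternative to the lattice of closed subspaces of a Hilbert space. Schneider and Thom~\cite{ST} recently showed how far apart the two settings are: the natural symmetry group of a non-discrete irreducible continuous geometry cannot act continuously by unitary operators, except trivially. On the other hand, every Hausdorff topological group acts faithfully by linear isometries on \emph{some} Banach space. One may therefore ask what a Banach space must look like in order to accommodate these symmetries. We show that it must contain a copy of $\ell^{1}$.

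A \emph{continuous ring} is a von Neumann regular ring whose principal right ideals form a continuous geometry. If such a ring $R$ is irreducible, then it has a unique rank function $\rk \colon R \to [0,1]$, and the metric $(a,b) \mapsto \rk(a-b)$ makes the unit group $\GL(R)$ a topological group. Apart from matrix rings over division rings, these rings are non-discrete; see~\cite[Section~3]{ST} for an overview. Examples are the algebra of operators affiliated with a $\mathrm{II}_{1}$ factor and the rank completion $\M_{\infty}(F)$ of $\varinjlim \M_{2^{k}}(F)$ for a field $F$. If $F$ is finite, then the group $\GL(\M_{\infty}(F))$ is Polish.

A topological group without non-trivial continuous unitary representations is called \emph{exotic}. The first examples are due to Herer and Christensen~\cite{HC}. Exoticness was established for $\GL(\M_{\infty}(F))$ with $F$ finite by Carderi and Thom~\cite{CT}, and for all non-discrete irreducible, continuous rings in~\cite[Theorem~1.1]{ST}. Subsequently, Jiang~\cite{Jiang} proved it for the unit groups and additive groups of the analogous completions over arbitrary rings with a Sylvester matrix rank function. All of these results concern Hilbert space.

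Few groups are known to defy larger classes of Banach spaces. The group $\mathrm{Homeo}_{+}[0,1]$ has no non-trivial continuous isometric representation on a reflexive space by a theorem of Megrelishvili~\cite{Meg01}, and Pestov~\cite{Pestov} deduced the same for the isometry group $\Iso(\mathbb{U}_{1})$ of the Urysohn sphere. A much wider class is that of \emph{Rosenthal spaces}, the Banach spaces without a subspace isomorphic to $\ell^{1}$. It includes all reflexive spaces and all spaces with separable dual. Glasner and Megrelishvili showed that $\mathrm{Homeo}_{+}[0,1]$ does embed into the isometry group of a Rosenthal space, and they asked whether every Polish group does~\cite[Question~7.10]{GM}.

By a \emph{representation} of a group $G$ on a real or complex Banach space $X$ we mean a homomorphism $\pi$ into the group of bounded invertible operators on $X$. No uniform bound is assumed. If $G$ is a topological group, then $\pi$ is \emph{weakly continuous} if $g \mapsto \xi(\pi(g)v)$ is continuous for all $v \in X$ and $\xi \in X^{*}$. An \emph{$\ell^{1}$-sequence} is a sequence equivalent to the unit vector basis of $\ell^{1}$.

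\medskip

We prove the following.

\begin{thm}\label{theorem:main}
Let $R$ be a non-discrete irreducible, continuous ring and let $\pi$ be a weakly continuous representation of $\GL(R)$ on a Banach space $X$. Then the orbit of every non-fixed vector contains an $\ell^{1}$-sequence. In particular, if $X$ is a Rosenthal space, then $\pi$ is trivial.
\end{thm}

So the question of Glasner and Megrelishvili has a negative answer. The space $\ell^{1}$ is the right obstruction, for $\GL(R)$ embeds into the isometry group of a Banach space all of whose infinite-dimensional closed subspaces contain $\ell^{1}$ (Remark~\ref{remark:sharp}). The theorem also holds for the rings considered by Jiang and for many reducible rings (Theorem~\ref{theorem:general}).

The proofs in~\cite{CT,ST} rest on character theory, and the one in~\cite{Jiang} on a Kazhdan estimate. Neither tool is available here. Like Jiang, we treat all characteristics at once by working with integer matrices. Our main external inputs are Rosenthal's $\ell^{1}$ theorem~\cite{Rosenthal} and a theorem of Bourgain, Fremlin and Talagrand~\cite{BFT}. Using the canonical anticommutation relations, we find elementary matrices with an \emph{invertible} off-diagonal entry that act almost trivially. A variant of Mautner's lemma then produces solvable subgroups of arbitrarily small diameter whose fixed points are fixed by a large special linear group.

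The theorem has a purely dynamical form. A continuous action on a compact Hausdorff space $Y$ is \emph{tame} if no orbit in $C(Y)$ contains an $\ell^{1}$-sequence. A bounded right uniformly continuous function on a topological group is \emph{tame} if the set of its left translates contains no $\ell^{1}$-sequence; see~\cite{GM}.

\begin{cor}\label{corollary:tame}
Let $R$ be a non-discrete irreducible, continuous ring. Then every tame action of $\GL(R)$ is trivial, and every tame function on $\GL(R)$ is constant.
\end{cor}

Ibarluc\'ia proved that every tame function on $\Iso(\mathbb{U}_{1})$ which is also left uniformly continuous is constant, and he asked whether this group has any non-constant tame function~\cite[Theorem~4.13, Question~4.14]{Iba}. It does not.

\begin{cor}\label{corollary:urysohn}
The conclusions of Theorem~\ref{theorem:main} and Corollary~\ref{corollary:tame} hold for $\Iso(\mathbb{U}_{1})$ in place of $\GL(R)$.
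\end{cor}

On separable spaces, the results of~\cite{BS,Schneider} allow us to dispense with continuity. This extends~\cite[Corollary~1.3]{ST}.

\begin{cor}\label{corollary:abstract}
Let $R$ be a non-discrete irreducible, continuous ring. Then the abstract group $\GL(R)$ has no non-trivial representation on a separable Rosenthal space.
\end{cor}

Section~\ref{section:tame} develops two general principles for tame actions, and Section~\ref{section:matrices} supplies the matrix identities to which they will be applied. The two are combined in Section~\ref{section:solvable} to treat a limit of the groups $\SL_{2^{k}}(\Z)$, from which the results above are deduced in Section~\ref{section:proof}. In Section~\ref{section:question} we show that the additive group of $R$ has no non-trivial representation on a reflexive space, and we pose a problem.

\section{Dynamics of tame actions}\label{section:tame}

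Throughout this section, $G$ is an abstract group acting by homeomorphisms on a compact metrizable space $K$. For $A \subseteq G$, let $\Env(A)$ denote the closure of $\{ \xi \mapsto g\xi \mid g \in A \}$ in the compact space $K^{K}$. The map $p \mapsto p \circ q$ on $K^{K}$ is continuous for every $q \in K^{K}$, and $q \mapsto g \circ q$ is continuous for every $g \in G$. Applying the second fact and then the first, we obtain
\begin{equation}\label{eq:product}
\Env(A) \circ \Env(B) \, \subseteq \, \Env(AB) \qquad (A,B \subseteq G).
\end{equation}

We call the action \emph{tame} if every sequence in $G$ has a subsequence converging pointwise on $K$. This agrees with the definition in the introduction, by the first of the following two theorems.

\begin{thm}[\cite{Rosenthal}; \cite{Dor} for complex scalars]\label{theorem:rosenthal}
Every bounded sequence in a Banach space has a subsequence which is either weakly Cauchy or an $\ell^{1}$-sequence.
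\end{thm}

A topological space is \emph{Fr\'echet} if every point in the closure of a subset is the limit of a sequence from that subset.

\begin{thm}[{\cite[Theorem~3F]{BFT}}]\label{theorem:bft}
Let $P$ be a Polish space and let $C$ be a set of continuous functions $P \to [0,1]$ such that every sequence in $C$ has a pointwise convergent subsequence. Then the closure of $C$ in $[0,1]^{P}$ is Fr\'echet.
\end{thm}

\begin{lem}\label{lemma:sequences}
Suppose that the action is tame.
\begin{enumerate}[label=\textup{(\roman*)}]
\item\label{sequences.1} Every sequence in $\Env(G)$ has a convergent subsequence.
\item\label{sequences.2} If $A_{n} \subseteq G$ and $p \in \Env(A_{n})$ for all $n \in \N$, then there are $n_{0} < n_{1} < \ldots$ and $g_{k} \in A_{n_{k}}$ such that $g_{k} \to p$ pointwise.
\end{enumerate}
\end{lem}

\begin{proof}
Choose continuous functions $f_{j} \colon K \to [0,1]$ $(j \in \N)$ separating points, and let $P \defeq (K \times \N) \sqcup \{ \ast \}$. The map $\Phi \colon \Env(G) \times [0,1] \to [0,1]^{P}$ given by
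\[
\Phi(p,t)(\xi,j) \defeq f_{j}(p(\xi)), \qquad \Phi(p,t)(\ast) \defeq t
\]
is continuous and injective, hence a homeomorphism onto its compact image. Theorem~\ref{theorem:bft} applies to the dense subset $\{ \Phi(g,t) \mid g \in G, \, t \in [0,1] \}$ of that image. Thus $\Env(G) \times [0,1]$ is Fr\'echet. Compact Hausdorff Fr\'echet spaces are sequentially compact, which gives~\ref{sequences.1}. For~\ref{sequences.2}, note that $(p,0)$ lies in the closure of the image of $\bigcup_{n} A_{n} \times \{ 2^{-n} \}$.
\end{proof}

The next two lemmas use an alternation argument familiar from the study of independent sequences~\cite{Rosenthal} and of the independence property in model theory (cf.~\cite{Iba}). Let $\Fin$ denote the set of non-empty finite subsets of $\N = \{ 0,1,\ldots \}$. The first lemma says that a tame action cannot separate the relation $i \in S$ from its negation.

\begin{lem}\label{lemma:membership}
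Suppose that the action is tame. Let $A_{i},A_{i}'$ $(i \in \N)$ and $B_{S},B_{S}'$ $(S \in \Fin)$ be subsets of $G$ with $\Env(A_{i}) \cap \Env(A_{i}') \ne \emptyset$ and $\Env(B_{S}) \cap \Env(B_{S}') \ne \emptyset$ for all $i$ and $S$. Let $C,C' \subseteq G$ be such that
\[
A_{i}B_{S} \subseteq C \ \text{ whenever } i \in S, \qquad A_{i}'B_{S}' \subseteq C' \ \text{ whenever } i \notin S .
\]
Then $\Env(C) \cap \Env(C') \ne \emptyset$.
\end{lem}

\begin{proof}
Pick $p_{i} \in \Env(A_{i}) \cap \Env(A_{i}')$ and $q_{S} \in \Env(B_{S}) \cap \Env(B_{S}')$. By Lemma~\ref{lemma:sequences}\ref{sequences.1}, there are $i_{0} < i_{1} < \ldots$ such that $(p_{i_{k}})_{k}$ converges to some $p$. Put $S_{n} \defeq \{ i_{0},i_{2},\ldots,i_{2n} \}$ and let $q$ be a cluster point of $(q_{S_{n}})_{n}$.

If $k$ is even, then $i_{k} \in S_{n}$ for all large $n$. Hence $q \in \Env(\bigcup_{S \ni i_{k}} B_{S})$, and $p_{i_{k}} \circ q \in \Env(C)$ by~\eqref{eq:product}. If $k$ is odd, then $i_{k} \notin S_{n}$ for all $n$. Hence $q \in \Env(\bigcup_{S \not\ni i_{k}} B_{S}')$, and $p_{i_{k}} \circ q \in \Env(C')$. Therefore $p \circ q = \lim_{k} p_{i_{k}} \circ q$ belongs to both closed sets.
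\end{proof}

The second lemma is our substitute for the Mautner phenomenon.

\begin{lem}\label{lemma:mautner}
Suppose that the action is tame. Let $z$ and $u_{n},g_{n},z_{n}$ $(n \in \N)$ be elements of $G$ such that
\begin{itemize}
\item[---] $u_{n} \to \id_{K}$ and $z_{n} \to z$ pointwise on $K$,
\item[---] $u_{k}$ commutes with both $u_{n}$ and $g_{n}$ whenever $k \ne n$, and
\item[---] $g_{n}u_{n}g_{n}^{-1} = z_{n}u_{n}$ for all $n$.
\end{itemize}
Then every point of $K$ fixed by all the $g_{n}$ is fixed by $z$.
\end{lem}

\begin{proof}
Let $\psi \in K$ be fixed by all the $g_{n}$, and let $O$ be an open neighbourhood of $\psi$. For finite $S \subseteq \N$, put $\psi_{S} \defeq (\prod_{k \in S} u_{k})\psi$. The relations give
\begin{equation}\label{eq:switch}
g_{n}\psi_{S} = \psi_{S} \ \text{ if } n \notin S, \qquad g_{n}\psi_{S} = z_{n}\psi_{S} \ \text{ if } n \in S .
\end{equation}
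Any finite subset of $O$ is mapped into $O$ by $u_{n}$ for all large $n$. Passing to a recursively chosen subsequence, we may thus assume that $\psi_{S} \in O$ for all finite $S$. By tameness, we may assume in addition that $(g_{n})_{n}$ converges pointwise.

Let $\xi \in \overline{O}$ be a cluster point of $(\psi_{\{ 0,2,\ldots,2k \}})_{k}$. Since $g_{n}$ and $z_{n}$ are continuous, \eqref{eq:switch} shows that $g_{n}\xi = \xi$ for odd $n$ and $g_{n}\xi = z_{n}\xi$ for even $n$. As $(g_{n}\xi)_{n}$ converges, $z\xi = \xi$. So the closed set of $z$-fixed points meets the closure of every neighbourhood of $\psi$, and therefore contains $\psi$.
\end{proof}

\section{Rank functions and integer matrices}\label{section:matrices}

By a \emph{ranked ring} we mean a unital ring $R$ with a map $\rk \colon R \to [0,1]$ such that
\begin{itemize}
\item[---] $\rk(1) = 1$,
\item[---] $\rk(a+b) \leq \rk(a) + \rk(b)$ and $\rk(ab) \leq \min \{ \rk(a),\rk(b) \}$ for all $a,b \in R$,
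\item[---] $\rk(e+f) = \rk(e) + \rk(f)$ for all idempotents $e,f \in R$ with $ef = fe = 0$.
\end{itemize}
Irreducible, continuous rings and rings with a Sylvester matrix rank function are examples. The pseudo-metric $\rk(a-b)$ is bi-invariant on both $(R,+)$ and $\GL(R)$, and we give these groups the resulting topology.

For a unital ring $S$, we write $e_{ij}$ for the matrix units of $\M_{m}(S)$ and $\EL_{m}(S)$ for the group generated by the matrices $u_{ij}(s) \defeq 1 + se_{ij}$, where $s \in S$ and $i \ne j$. For distinct $i,j,l$, one has
\begin{equation}\label{eq:steinberg}
[u_{il}(s),u_{lj}(t)] \, = \, u_{ij}(st) .
\end{equation}

Most of our work takes place in the countable ring
\[
\Lambda \, \defeq \, \bigotimes\nolimits_{i \in \N} \M_{2}(\Z) \, = \, \varinjlim \M_{2^{k}}(\Z) .
\]
For $I \subseteq \N$, let $\Lambda_{I}$ be the unital subring generated by the tensor factors indexed by~$I$. We identify $\M_{2^{k}}(\Z)$ with $\Lambda_{\{ 0,\ldots,k-1 \}}$. Passing from $k$ to $k+1$ squares determinants, so
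\[
\GL(\Lambda) \, = \, \bigcup\nolimits_{k \in \N} \SL_{2^{k}}(\Z) .
\]
Setting $\rho(a) \defeq 2^{-k}\rank_{\Q}(a)$ for $a \in \M_{2^{k}}(\Z)$ makes $\Lambda$ a ranked ring.

\begin{lem}\label{lemma:rank}
Let $a,b \in \Lambda$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item\label{rank.1} If $a \in \Lambda_{I}$ and $b \in \Lambda_{J}$ with $I \cap J = \emptyset$, then $ab = ba$ and $\rho(ab) = \rho(a)\rho(b)$.
\item\label{rank.2} If $c \in a\Lambda \cap b\Lambda$, then there is $d \in \Lambda$ with $a\Lambda + b\Lambda = d\Lambda$ and $\rho(d) \leq \rho(a) + \rho(b) - \rho(c)$.
\item\label{rank.3} If $\iota$ is a unital ring homomorphism from $\Lambda$ to a ranked ring, then $\rk(\iota(a)) \leq \rho(a)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part~\ref{rank.1} is the multiplicativity of rank under Kronecker products.

For~\ref{rank.2}, work in $\M_{n}(\Z)$ with $n = 2^{k}$ large. The columns of $a$ and $b$ generate a subgroup of $\Z^{n}$. This subgroup is generated by $n$ vectors, which we take as the columns of $d$. Over $\Q$, the column space of $d$ is the sum of those of $a$ and $b$, and the column space of $c$ lies in their intersection.

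For~\ref{rank.3}, let $a \in \M_{n}(\Z)$ have rank $r$. By the Smith normal form, $a = a'(e_{11} + \ldots + e_{rr})a''$ for some $a',a'' \in \M_{n}(\Z)$. The orthogonal idempotents $\iota(e_{ii})$ sum to $1$ and have equal rank, because $e_{ii} = e_{ij}e_{jj}e_{ji}$. Hence $\rk(\iota(a)) \leq r/n$.
\end{proof}

The following elements come from the Jordan--Wigner realization~\cite{JW} of the canonical anticommutation relations.

\begin{lem}\label{lemma:car}
Let $I \subseteq \N$ be infinite. There are $x_{i},y_{S} \in \Lambda_{I}$ $(i \in \N, \, S \in \Fin)$ such that $x_{i}^{2} = y_{S}^{2} = 0$, $\rho(x_{i}) = \rho(y_{S}) = \tfrac{1}{2}$, and
\[
x_{i}y_{S} + y_{S}x_{i} \, = \, \begin{cases} 1 & \text{if } i \in S, \\ 0 & \text{if } i \notin S. \end{cases}
\]
Moreover, $\rho(x_{i}y_{S}) \geq \tfrac{1}{4}$ if $i \notin S$.
\end{lem}

\begin{proof}
We may assume that $I = \N$. Let $\sigma \defeq \diag(1,-1)$ and
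\[
x_{i} \defeq \sigma^{\otimes i} \otimes e_{12}, \qquad y_{i} \defeq \sigma^{\otimes i} \otimes e_{21}, \qquad y_{S} \defeq \sum\nolimits_{j \in S} y_{j} .
\]
Then $x_{i}^{2} = y_{i}^{2} = 0$ and $x_{i}y_{i} + y_{i}x_{i} = 1$. Since $\sigma$ anticommutes with $e_{12}$ and $e_{21}$, the element $y_{j}$ anticommutes with $x_{i}$ and $y_{i}$ for $j \ne i$. This gives the asserted relations.

A square-zero element has rank at most $\tfrac{1}{2}$, while $xy + yx = 1$ forces $\rho(x),\rho(y) \geq \tfrac{1}{2}$. Finally, if $i \notin S$, then
\[
y_{S} \, = \, (y_{i}x_{i} + x_{i}y_{i})y_{S} \, = \, y_{i}(x_{i}y_{S}) - (x_{i}y_{S})y_{i} ,
\]
so $\tfrac{1}{2} \leq 2\rho(x_{i}y_{S})$.
\end{proof}

\begin{lem}\label{lemma:dichotomy}
Let $I = I_{0} \sqcup I_{1} \sqcup I_{2} \subseteq \N$ with $I_{0}$ infinite, and let $x_{i},y_{S} \in \Lambda_{I_{0}}$ be as in Lemma~\ref{lemma:car}. Let $a \in \Lambda_{I_{1}}$ and $b \in \Lambda_{I_{2}}$.
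\begin{enumerate}[label=\textup{(\roman*)}]
\item If $i \in S$ and $a,b \in \GL(\Lambda_{I})$, then $x_{i}a + y_{S}b \in \GL(\Lambda_{I})$.
\item If $i \notin S$ and $\rho(a),\rho(b) \leq \theta \leq 1$, then $\rho(x_{i}a + y_{S}b) \leq \theta - \theta^{2}/4$.
\end{enumerate}
\end{lem}

\begin{proof}
The elements $a$ and $b$ commute with each other and with $x_{i}$ and $y_{S}$. If $i \in S$, then $(x_{i}a + y_{S}b)^{2} = ab$, which proves~(i). If $i \notin S$, then
\[
x_{i}y_{S}ab \, = \, (x_{i}a)(y_{S}b) \, = \, -(y_{S}b)(x_{i}a) \, \in \, x_{i}a\Lambda \cap y_{S}b\Lambda .
\]
By Lemma~\ref{lemma:rank}\ref{rank.1} and~\ref{rank.2}, it follows that
\begin{align*}
\rho(x_{i}a + y_{S}b) \, &\leq \, \tfrac{\rho(a)}{2} + \tfrac{\rho(b)}{2} - \tfrac{\rho(a)\rho(b)}{4} \\
&= \, 1 - \bigl(1 - \tfrac{\rho(a)}{2}\bigr)\bigl(1 - \tfrac{\rho(b)}{2}\bigr) \, \leq \, \theta - \tfrac{\theta^{2}}{4} . \qedhere
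\end{align*}
\end{proof}

Next we construct many elements $\beta$ that are almost conjugate to $\beta + 1$.

\begin{lem}\label{lemma:pascal}
Let $F,I \subseteq \N$ be disjoint, with $F$ finite. There is $c \in \Lambda_{F}$ such that, for every $b \in \GL(\Lambda_{I})$, some $\gamma \in \GL(\Lambda_{F \cup I})$ satisfies
\[
\rho\bigl(\gamma cb\gamma^{-1} - cb - 1\bigr) \, \leq \, 2^{-\vert F \vert} .
\]
\end{lem}

\begin{proof}
Put $d \defeq 2^{\vert F \vert}$. Identify $\Lambda_{F}$ with the endomorphism ring of the group of integer polynomials of degree less than $d$, and index the matrix units by $0,\ldots,d-1$ according to the basis $1,t,\ldots,t^{d-1}$. Let $c \defeq \sum_{j < d-1} e_{j+1,j}$, and let $s \in \GL(\Lambda_{F})$ be the substitution $f(t) \mapsto f(t+1)$. If $\deg f < d-1$, then both $sc$ and $(c+1)s$ send $f$ to $(t+1)f(t+1)$. Hence $\rho(scs^{-1} - c - 1) \leq 1/d$.

Given $b$, the unit $h \defeq \sum_{j<d} e_{jj}b^{j}$ of $\Lambda_{F \cup I}$ satisfies $hch^{-1} = cb$. For $\gamma \defeq hsh^{-1}$, we obtain $\gamma cb\gamma^{-1} - cb - 1 = h(scs^{-1} - c - 1)h^{-1}$.
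\end{proof}

We close this section with Gaussian elimination in the form due to Bass~\cite{Bass}. A unital ring $S$ has \emph{stable rank at most $r$} if, whenever $n > r$ and $\sum_{i \leq n} Sa_{i} = S$, there are $t_{i} \in S$ with $\sum_{i<n} S(a_{i} + t_{i}a_{n}) = S$. The ring $\Z$ has stable rank two.

\begin{remark}\label{remark:gauss}
Let $S$ have stable rank at most $r$, where $1 \leq r < n$, and let $g \in \GL_{n}(S)$. By adding multiples of the last row to the other rows, we can arrange that the first $n-1$ entries of the last column generate $S$ as a left ideal. Adding a combination of the other rows to the last one then makes the corner entry equal to $1$. Now clear the last column by row operations and the last row by column operations. Altogether,
\[
h_{3}h_{2}h_{1}gh_{4} \, = \, \diag(g',1)
\]
with $g' \in \GL_{n-1}(S)$, where each $h_{i} \in \EL_{n}(S)$ differs from the identity in a single row or a single column.
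\end{remark}

\begin{lem}\label{lemma:bounded}
Every weakly continuous representation $\pi$ of $\GL(\Lambda)$ is uniformly bounded.
\end{lem}

\begin{proof}
By the uniform boundedness principle, $\pi$ is bounded along every sequence tending to $1$. So it is bounded on $U \defeq \{ h \in \GL(\Lambda) \mid \rho(h-1) \leq \delta \}$ for some $\delta > 0$.

Given $g \in \GL(\Lambda)$, choose $n = 2^{k} \geq 4/\delta$ with $g \in \GL_{n}(\Z)$. Iterating Remark~\ref{remark:gauss} down to a $2 \times 2$ block, we write $g$ as a product of at most $4n$ matrices $h \in \GL_{n}(\Z)$ with $\rank_{\Q}(h-1) \leq 2$. Any product of at most $\lfloor \delta n/2 \rfloor$ of these lies in $U$, and $\lfloor \delta n/2 \rfloor \geq \delta n/4$. Hence $g$ is a product of at most $\lceil 16/\delta \rceil$ elements of $U$.
\end{proof}

\section{Solvable subgroups and lack of tame orbits}\label{section:solvable}

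The aim of this section is the analogue of Theorem~\ref{theorem:main} for $\GL(\Lambda)$. We begin with the additive group of $\Lambda$. Although units are at maximal distance from $0$, a tame action cannot keep them away from the identity map.

\begin{prop}\label{proposition:units}
Let $(\Lambda,+)$ act tamely on a compact metrizable space $K$, with continuous orbit maps. Then $\id_{K} \in \Env(c\GL(\Lambda_{I}))$ for all $c \in \Lambda$ and all infinite $I \subseteq \N$.
\end{prop}

\begin{proof}
Put $D_{I}(\theta) \defeq \{ b \in \Lambda_{I} \mid \rho(b) \leq \theta \}$. Let $\theta_{0} \defeq 1$ and $\theta_{k+1} \defeq \theta_{k} - \theta_{k}^{2}/4$. This sequence is positive and decreasing, and the recursion forces its limit to be $0$. We claim that, for every $k \in \N$,
\begin{equation}\label{eq:claim}
\Env(c\GL(\Lambda_{I})) \cap \Env(cD_{I}(\theta_{k})) \ne \emptyset \quad \text{for all } c \in \Lambda \text{ and all infinite } I \subseteq \N .
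\end{equation}
For $k = 0$, this holds because $1 \in \GL(\Lambda_{I}) \cap D_{I}(1)$.

Assume~\eqref{eq:claim} for some $k$, and let $c$ and $I$ be given. Partition $I$ into infinite sets $I_{0},I_{1},I_{2}$, take $x_{i},y_{S} \in \Lambda_{I_{0}}$ from Lemma~\ref{lemma:car}, and define
\begin{align*}
A_{i} &\defeq cx_{i}\GL(\Lambda_{I_{1}}), & A_{i}' &\defeq cx_{i}D_{I_{1}}(\theta_{k}), \\
B_{S} &\defeq cy_{S}\GL(\Lambda_{I_{2}}), & B_{S}' &\defeq cy_{S}D_{I_{2}}(\theta_{k}) .
\end{align*}
The induction hypothesis, applied to the pairs $(cx_{i},I_{1})$ and $(cy_{S},I_{2})$, gives $\Env(A_{i}) \cap \Env(A_{i}') \ne \emptyset$ and $\Env(B_{S}) \cap \Env(B_{S}') \ne \emptyset$. By Lemma~\ref{lemma:dichotomy},
\[
A_{i} + B_{S} \subseteq c\GL(\Lambda_{I}) \ \text{ if } i \in S, \qquad A_{i}' + B_{S}' \subseteq cD_{I}(\theta_{k+1}) \ \text{ if } i \notin S .
\]
Lemma~\ref{lemma:membership} now yields~\eqref{eq:claim} for $k+1$.

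Finally, let $W$ be a closed neighbourhood of $\id_{K}$ in $K^{K}$. The map $\Lambda \to K^{K}$ is continuous, and $\rho \leq \theta_{k}$ on $cD_{I}(\theta_{k})$. So $\Env(cD_{I}(\theta_{k})) \subseteq W$ for large $k$, and $W$ meets $\Env(c\GL(\Lambda_{I}))$ by~\eqref{eq:claim}. As the latter set is closed and $W$ was arbitrary, it contains $\id_{K}$.
\end{proof}

\begin{prop}\label{proposition:solvable}
Let $\GL(\Lambda)$ act tamely on a compact metrizable space $K$, with continuous orbit maps, and let $m = 2^{k} \geq 4$. There is a solvable subgroup $H \leq \GL(\Lambda)$ such that $\rho(h-1) \leq 2/m$ for all $h \in H$ and every $H$-fixed point of $K$ is fixed by $\SL_{m}(\Z)$.
\end{prop}

\begin{proof}
Write $\Lambda = \M_{m}(\Lambda')$, where $\Lambda' \defeq \Lambda_{\{ k,k+1,\ldots \}}$ is a shifted copy of $\Lambda$. Through $b \mapsto u_{m1}(b)$, the group $(\Lambda',+)$ acts tamely on $K$ with continuous orbit maps.

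Choose pairwise disjoint sets $F_{n},I_{n} \subseteq \{ k,k+1,\ldots \}$ $(n \in \N)$, with $I_{n}$ infinite, $F_{n}$ finite, and $\vert F_{n} \vert \to \infty$. Let $c_{n} \in \Lambda_{F_{n}}$ be given by Lemma~\ref{lemma:pascal}. By Proposition~\ref{proposition:units} and Lemma~\ref{lemma:sequences}\ref{sequences.2}, after passing to a subsequence we find $b_{n} \in \GL(\Lambda_{I_{n}})$ such that
\[
u_{n} \, \defeq \, u_{m1}(c_{n}b_{n}) \, \longrightarrow \, \id_{K} \quad \text{pointwise}.
\]
Lemma~\ref{lemma:pascal} provides $\gamma_{n} \in \GL(\Lambda_{F_{n} \cup I_{n}})$ and $r_{n} \in \Lambda'$ with
\[
\gamma_{n}c_{n}b_{n}\gamma_{n}^{-1} \, = \, c_{n}b_{n} + 1 + r_{n}, \qquad \rho(r_{n}) \to 0 .
\]
Put
\[
g_{n} \defeq \diag(\gamma_{n},1,\ldots,1,\gamma_{n}), \qquad z_{n} \defeq u_{m1}(1 + r_{n}), \qquad z \defeq u_{m1}(1) .
\]
We have $g_{n}u_{m1}(b)g_{n}^{-1} = u_{m1}(\gamma_{n}b\gamma_{n}^{-1})$ for all $b \in \Lambda'$, and the rings $\Lambda_{F_{n} \cup I_{n}}$ commute with one another. Also, $z_{n} \to z$ in $\GL(\Lambda)$ and hence pointwise on $K$. So the hypotheses of Lemma~\ref{lemma:mautner} are satisfied.

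The group $\Gamma \defeq \langle \gamma_{n} \mid n \in \N \rangle$ is abelian. Therefore
\[
H \, \defeq \, \left\{ \left. \begin{pmatrix} \gamma & \ast & \ast \\ 0 & 1_{m-2} & \ast \\ 0 & 0 & \gamma \end{pmatrix} \in \M_{m}(\Lambda') \ \right\vert \ \gamma \in \Gamma \right\}
\]
is an extension of a nilpotent group by an abelian one, and thus solvable. If $h \in H$, then $h - 1 \in e_{11}\Lambda + \Lambda e_{mm}$, so $\rho(h-1) \leq 2/m$.

Let $\psi \in K$ be fixed by $H$. Its stabilizer contains $u_{1j}(1)$ for $j \ne 1$ and $u_{im}(1)$ for $i \ne m$. It contains every $g_{n}$, so by Lemma~\ref{lemma:mautner} it also contains $u_{m1}(1)$. By~\eqref{eq:steinberg}, it then contains $u_{i1}(1)$ for all $i \ne 1$, and hence all the $u_{ij}(1)$. These generate $\SL_{m}(\Z)$.
\end{proof}

\begin{thm}\label{theorem:integers}
Let $\pi$ be a weakly continuous representation of $\GL(\Lambda)$ on a Banach space $X$. If the orbit of $v \in X$ contains no $\ell^{1}$-sequence, then $v$ is fixed.
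\end{thm}

\begin{proof}
Let $G \defeq \GL(\Lambda)$. We may assume that $X$ is the closed linear span of the countable set $\pi(G)v$. By Lemma~\ref{lemma:bounded}, we may pass to the equivalent norm $\sup_{g} \Vert \pi(g)\,\cdot\, \Vert$ and assume that $\pi$ is isometric. The unit ball $K$ of $X^{*}$ is compact and metrizable in the weak-$*$ topology. The formula $g\xi \defeq \xi \circ \pi(g)^{-1}$ defines an action of $G$ on $K$ by affine homeomorphisms, with continuous orbit maps.

This action is tame. Indeed, by Theorem~\ref{theorem:rosenthal} and a diagonal argument, every sequence in $G$ has a subsequence $(g_{n})_{n}$ such that $(\pi(g_{n})^{-1}w)_{n}$ is weakly Cauchy for every $w \in \pi(G)v$. By linearity and density, the same then holds for every $w \in X$. So $(g_{n})_{n}$ converges pointwise on $K$.

Now let $g \in G$, $w \defeq \pi(g)v - v$, and $\phi \in K$. For every sufficiently large $m = 2^{k}$, we have $g \in \SL_{m}(\Z)$. Take $H$ from Proposition~\ref{proposition:solvable}. Applying the Markov--Kakutani theorem along the derived series of $H$, we find an $H$-fixed point $\psi$ in the weak-$*$ closed convex hull of $H\phi$. Then $\psi$ is fixed by $\SL_{m}(\Z)$, so $\psi(w) = 0$. Consequently,
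\[
\vert \phi(w) \vert \, = \, \vert \psi(w) - \phi(w) \vert \, \leq \, \sup \bigl\{ \vert (h\phi)(w) - \phi(w) \vert \ \big\vert \ h \in G, \ \rho(h-1) \leq \tfrac{2}{m} \bigr\} .
\]
By weak continuity, the right-hand side tends to $0$ as $m \to \infty$. Thus $\phi(w) = 0$ for all $\phi \in K$, and $w = 0$.
\end{proof}

\section{Proof of the main result}\label{section:proof}

We prove Theorem~\ref{theorem:main} in a form that includes the rings of~\cite{Jiang}. These are built from a unital ring $S$ with a Sylvester matrix rank function and integers $1 = n_{0} < n_{1} < \ldots$ with $n_{k} \mid n_{k+1}$. The normalized ranks are compatible with the block-diagonal embeddings $\M_{n_{k}}(S) \to \M_{n_{k+1}}(S)$, and we call the Hausdorff completion $R$ of $\varinjlim \M_{n_{k}}(S)$ a \emph{matricial completion}. By~\cite[Proposition~4.3]{Jiang}, the images of the groups $\EL_{n_{k}}(S)$ form an increasing chain with dense union in $\GL(R)$.

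\begin{lem}\label{lemma:matricial}
Let $R$ be a matricial completion as above and let $k \in \N$. There is a unital ring homomorphism $\Lambda \to R$ whose image commutes with the image of $\M_{n_{k}}(S)$.
\end{lem}

\begin{proof}
The inductive limit is $\M_{n_{k}}(S) \otimes \bigotimes_{l \geq k} \M_{d_{l}}(\Z)$ with $d_{l} \defeq n_{l+1}/n_{l} \geq 2$. Pairing off basis vectors, we find in the factor $\M_{d_{l}}(\Z)$ a system of $2 \times 2$ matrix units $e^{(l)}_{st}$ such that $f_{l} \defeq 1 - e^{(l)}_{11} - e^{(l)}_{22}$ is either $0$ or a single diagonal matrix unit.

Let $L = \{ l_{0} < l_{1} < \ldots \}$ be an infinite subset of $\{ k,k+1,\ldots \}$. Since $\rk(f_{l_{0}} \cdots f_{l_{j-1}}) \leq 2^{-j}$, the series
\[
e^{L}_{st} \, \defeq \, \sum\nolimits_{j \in \N} f_{l_{0}} \cdots f_{l_{j-1}}e^{(l_{j})}_{st} \qquad (s,t \in \{ 1,2 \})
\]
converge in $R$. Their $j$-th terms are matrix units for the idempotent $f_{l_{0}} \cdots f_{l_{j-1}}(1 - f_{l_{j}})$. These idempotents are pairwise orthogonal with sum~$1$. So the $e^{L}_{st}$ define a unital homomorphism $\M_{2}(\Z) \to R$, whose image commutes with that of $\M_{n_{k}}(S)$. Disjoint sets $L$ give commuting images, and it remains to choose infinitely many pairwise disjoint ones.
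\end{proof}

\begin{thm}\label{theorem:general}
Let $R$ be a ranked ring satisfying one of the following conditions.
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{general.a} $R$ has stable rank one, and there is a unital ring homomorphism $\Lambda \to R$.
\item\label{general.b} $R$ is a matricial completion.
\end{enumerate}
Let $\pi$ be a weakly continuous representation of $\GL(R)$ on a Banach space $X$. If the orbit of $v \in X$ contains no $\ell^{1}$-sequence, then $v$ is fixed.
\end{thm}

\begin{proof}
Let $N$ be the pointwise stabilizer of the orbit of $v$. It is a normal subgroup of $\GL(R)$, and it is closed by weak continuity. We have to show that $N$ is dense.

Let $\iota \colon \Lambda \to R$ be any unital ring homomorphism. It is continuous by Lemma~\ref{lemma:rank}\ref{rank.3}. Theorem~\ref{theorem:integers}, applied to $\pi \circ \iota$ and each vector in the orbit of $v$, gives $\iota(\GL(\Lambda)) \subseteq N$. For $m = 2^{k} \geq 4$, the matrix units $\iota(e_{ij})$ identify $R$ with $\M_{m}(C_{m})$, where $C_{m}$ is their centralizer in $R$. Since $N$ is normal and contains all the $u_{ij}(1)$, it follows from~\eqref{eq:steinberg} that
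\begin{equation}\label{eq:elementary}
\EL_{m}(C_{m}) \, \subseteq \, N .
\end{equation}

\emph{Case}~\ref{general.a}. A ring $C$ has stable rank one if and only if $\M_{m}(C)$ does~\cite[Theorem~3]{Vaserstein}. So Remark~\ref{remark:gauss} allows us to write any $g \in \GL(R)$ as $h\diag(s,1,\ldots,1)h'$ with $h,h' \in \EL_{m}(C_{m})$ and $s \in \GL(C_{m})$. Then $hh' \in N$ and $\rk(g - hh') \leq 1/m$. As $m$ can be arbitrarily large, $N$ is dense.

\emph{Case}~\ref{general.b}. Let $n_{l} \geq 3$ and let $E$ be the image of $\EL_{n_{l}}(S)$ in $\GL(R)$. The group $E$ is perfect by~\eqref{eq:steinberg}. By Lemma~\ref{lemma:matricial}, we can choose $\iota$ such that $E \subseteq \GL(C_{4})$. An element $h \in E$ then corresponds to $\diag(h,h,h,h) \in \M_{4}(C_{4})$. By Whitehead's lemma, a diagonal matrix with entries in the commutator subgroup of $\GL(C_{4})$ lies in $\EL_{4}(C_{4})$. Hence $E \subseteq N$ by~\eqref{eq:elementary}, and $N$ is dense by Jiang's result quoted above.
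\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
Continuous rings are unit-regular and therefore have stable rank one~\cite[Corollary~13.23, Proposition~4.12]{Goodearl}. By~\cite[Lemma~3.9]{ST}, the ring $R$ contains a unital copy of $\M_{\infty}(F)$, where the field $F$ is the centre of $R$. Composing with the natural map $\Lambda \to \M_{\infty}(F)$, we see that Theorem~\ref{theorem:general}\ref{general.a} applies.
\end{proof}

\begin{remark}\label{remark:sharp}
Let $R$ be as in Theorem~\ref{theorem:main}. Equip $\GL(R)$ with the metric $\sqrt{\rk(g-h)}$ and adjoin a base point at distance $1$ from all other points. Let $X$ be the Lipschitz-free space over the resulting pointed metric space. Left translation, fixing the base point, induces an isometric representation $\pi$ of $\GL(R)$ on $X$. The point masses $\delta_{h}$ span a dense subspace and satisfy
\[
\Vert \pi(g)\delta_{h} - \delta_{h} \Vert \, = \, \sqrt{\rk(g-1)} .
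\]
So $\pi$ is a topological embedding for the strong operator topology. By a theorem of Kalton~\cite[Theorem~4.6]{Kalton}, the free space over the square root of a metric has the Schur property. Hence every infinite-dimensional closed subspace of $X$ contains $\ell^{1}$. Thus, while $\ell^{1}$ embeds into every space carrying a non-trivial weakly continuous representation of $\GL(R)$, no infinite-dimensional Rosenthal space does.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{corollary:tame}]
A continuous action on a compact Hausdorff space $Y$ induces a strongly continuous representation on $C(Y)$. If the action is tame, then this representation is trivial by Theorem~\ref{theorem:main}, and so is the action. Likewise, left translation is strongly continuous on the space of bounded right uniformly continuous functions, and its fixed vectors are the constants.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:urysohn}]
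We argue as Pestov~\cite{Pestov} did for reflexive spaces. By results of Uspenskij~\cite{Uspenskij}, the group $\Iso(\mathbb{U}_{1})$ is topologically simple and contains a copy of every Polish group, in particular of $\GL(\M_{\infty}(\F_{2}))$. Consider a weakly continuous representation and an orbit containing no $\ell^{1}$-sequence. The pointwise stabilizer of this orbit is a closed normal subgroup. By Theorem~\ref{theorem:main} it contains that copy, so it is the whole group. The statements about tame actions and functions follow as in the preceding proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:abstract}]
Let $\pi$ be a representation on a separable Rosenthal space $X \ne \{ 0 \}$. Then
\[
(g,h) \, \longmapsto \, \log \max \bigl\{ \Vert \pi(g^{-1}h) \Vert, \Vert \pi(h^{-1}g) \Vert \bigr\}
\]
is a left-invariant pseudo-metric on $\GL(R)$. By~\cite{Schneider}, every isometric action of the abstract group $\GL(R)$ has bounded orbits. So $\pi$ is uniformly bounded, and after renorming it is isometric. The linear isometry group of $X$ is a separable topological group in the strong operator topology. Every homomorphism from $\GL(R)$ to a separable topological group is continuous~\cite[Theorem~1.3]{BS}, and so Theorem~\ref{theorem:main} applies.
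\end{proof}

\section{A question about additive groups}\label{section:question}

Jiang~\cite{Jiang} proved that the additive group of a matricial completion is exotic, by estimating the projections onto the vectors fixed by subgroups of small rank. Combining such projections with Lemma~\ref{lemma:car} and an exchange of limits in the manner of Grothendieck~\cite{Grothendieck}, we can pass from Hilbert spaces to reflexive ones. The next result covers both matricial completions and non-discrete irreducible, continuous rings.

\begin{prop}\label{proposition:additive}
Let $R$ be a ranked ring with a unital ring homomorphism $\iota \colon \Lambda \to R$. Then every weakly continuous representation $\pi$ of $(R,+)$ on a reflexive Banach space $X$ is trivial.
\end{prop}

\begin{proof}
As in Lemma~\ref{lemma:bounded}, $\pi$ is bounded on a ball around $0$. For $m = 2^{k}$, every $a \in R$ is the sum of the $m$ elements $\iota(e_{ii})a$, each of rank at most $1/m$. So $\pi$ is uniformly bounded.

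For $c \in \Lambda$, let $P_{c}$ be the mean ergodic projection of the abelian group $\pi(\iota(c)R)$; see~\cite{AB}. It is a strong limit of convex combinations of these operators, and $P_{c}v$ is the unique $\iota(c)R$-fixed vector in the closed convex hull of $\pi(\iota(c)R)v$. Hence the $P_{c}$ are uniformly bounded and commute, and $P_{a}P_{b} = P_{d}$ whenever $a\Lambda + b\Lambda = d\Lambda$. Fix $v \in X$ and $\xi \in X^{*}$, and put
\[
\omega(t) \, \defeq \, \sup \{ \vert \xi(P_{c}v - v) \vert \mid c \in \Lambda, \ \rho(c) \leq t \} .
\]
Weak continuity gives $\omega(t) \to 0$ as $t \to 0$.

Let $c \in \Lambda_{F}$ with $F$ finite and $\rho(c) \leq t$. Take $x_{i},y_{S} \in \Lambda_{\N \setminus F}$ from Lemma~\ref{lemma:car}, and put $a_{i} \defeq cx_{i}$ and $b_{j} \defeq cy_{\{ 0,\ldots,j \}}$. If $i \leq j$, then $a_{i}\Lambda + b_{j}\Lambda = c\Lambda$. If $i > j$, then $cx_{i}y_{\{ 0,\ldots,j \}} \in a_{i}\Lambda \cap b_{j}\Lambda$, so Lemma~\ref{lemma:rank} gives $a_{i}\Lambda + b_{j}\Lambda = d\Lambda$ with $\rho(d) \leq \tfrac{3}{4}t$.

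By reflexivity, the two iterated limits of $(P_{a_{i}}^{*}\xi)(P_{b_{j}}v) - \xi(v)$ along a free ultrafilter on $\N$ coincide. One of them is $\xi(P_{c}v - v)$, and the other has modulus at most $\omega(\tfrac{3}{4}t)$. Thus $\omega(t) \leq \omega(\tfrac{3}{4}t)$ for all $t$, whence $\omega(1) = 0$. As $v$ and $\xi$ were arbitrary, $P_{1} = \id_{X}$, which means that $\pi$ is trivial.
\end{proof}

Every weakly almost periodic function is a matrix coefficient of a continuous isometric representation on a reflexive space~\cite{Meg03}. So the abelian Polish group $(\M_{\infty}(\F_{2}),+)$ has only constant weakly almost periodic functions.

We have not been able to extend Proposition~\ref{proposition:additive} to Rosenthal spaces. Proposition~\ref{proposition:units} concerns the additive group alone, but Lemma~\ref{lemma:mautner} says nothing about abelian groups.

\begin{problem}
Let $R$ be a non-discrete irreducible, continuous ring. Is every tame function on $(R,+)$ constant?
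\end{problem}

\end{document}
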